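\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\AA{{\mathbb A}}\def\BB{{\mathbb B}}\def\CC{{\mathbb C}}\def\FF{{\mathbb F}}
\def\GG{{\mathbb G}}\def\HH{{\mathbb H}}\def\KK{{\mathbb K}}\def\LL{{\mathbb L}}
\def\MM{{\mathbb M}}\def\NN{{\mathbb N}}\def\PP{{\mathbb P}}\def\QQ{{\mathbb Q}}
\def\TT{{\mathbb T}}\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}\def\Ecal{{\mathcal E}}\def\Fcal{{\mathcal F}}
\def\Vcal{{\mathcal V}}\def\Xcal{{\mathcal X}}\def\Ycal{{\mathcal Y}}
\def\Mb{{\mathbf M}}\def\Fb{{\mathbf F}}\def\Hfrak{{\mathfrak H}}\def\Sfrak{{\mathfrak S}}
\def\la{\langle}\def\ra{\rangle}\def\bs{\backslash}\def\eps{\varepsilon}
\def\Fi{{\mathrm{Fi}}}\def\Suz{{\mathrm{Suz}}}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\U}{U}\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Orth}{O}\DeclareMathOperator{\disc}{disc}
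\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\aut}{Aut}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{Im}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Cubic fourfolds moduli and the Fischer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The cubic fourfolds with a symmetry of order three whose eigenspaces have dimensions $3,2,1$ are parametrized by an open subset of a $7$-dimensional ball quotient. We prove that, after extraction of one square root, this moduli space has a Galois cover with group the Fischer group $\Fi_{24}$, in which Picard-Lefschetz monodromy is given by $3$-transpositions. Its nodal strata give $\Fi_{23}$ and $\Fi_{22}$. The cover is derived from the Bimonster cover of the Allcock ball quotient and descends to $\QQ$. We deduce that the sporadic group $\Fi_{24}'$ is the Galois group of an everywhere unramified extension of infinitely many imaginary quadratic fields.
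\end{abstract}
\maketitle

\section*{Introduction}
The monstrous proposal of Allcock \cite{A:proposal}, now a theorem of Engel and Looijenga \cite{EL}, equips a $13$-dimensional ball quotient $\Xcal$ with a ramified cover whose group is the Bimonster $\Mb\wr\mu_2$. Behind the proposal was the hope for a moduli problem whose objects have markings that are permuted by a sporadic group, as the markings of a cubic surface are permuted by $W(E_6)$. So far moduli problems have been attached only to loci in $\Xcal$ over which the covering group is a classical or a symmetric group. The largest of these is the moduli space of cubic threefolds, for which Looijenga \cite{L} finds an orthogonal group over $\FF_2$. That paper and the work of Allcock and Basak \cite{AB:DM} are the foundation of \cite{EL}. Looijenga also points to a locus whose group should involve $\Fi_{23}$ and asks what it parametrizes.

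We show here that all three sporadic Fischer groups occur as covering groups for a moduli space of cubic hypersurfaces. Since these hypersurfaces make up a linear system, this has consequences in number theory.
\\

In order to state the result, let $\sigma=\mathrm{diag}(1,1,1,\omega,\omega,\omega^2)$, where $\omega=e^{2\pi i/3}$. The $\sigma$-invariant cubic forms make up a vector space $\Vcal$ of dimension $21$. They are the forms
\[
F=f(x_0,x_1,x_2)+g(y_0,y_1)+cz^3+z\,b(x,y),
\]
with $f$ and $g$ cubic and $b$ bilinear. The smooth locus $\Vcal^\circ$ is the complement of four irreducible hypersurfaces: the zero sets of $\disc f$, $\disc g$ and $c$, and the \emph{nodal divisor} $\Delta$, whose general member has three nodes permuted by $\sigma$. Let $\tilde\Vcal^\circ\to\Vcal^\circ$ be the double cover defined by $\sqrt{\disc f}$. Recall that $\Fi_{24}$ is generated by a class of $306936$ involutions, its \emph{$3$-transpositions}, and contains the simple group $\Fi_{24}'$ with index two.

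\begin{maintheorem}\label{thm:A}
There is a connected Galois cover of $\tilde\Vcal^\circ$ with group $\Fi_{24}$, pulled back from the corresponding double cover of the moduli stack, with the following properties.
\begin{enumerate}
\item[(i)] A meridian of $\Delta$ has a $3$-transposition as its monodromy.
\item[(ii)] The decomposition group of $\Delta$ is $2\times\Fi_{23}$. The locus of cubics with six nodes has a component whose decomposition group contains $2\times 2.\Fi_{22}$ with index at most two.
\item[(iii)] Fix nonsingular $f$ and $g$ and $c\neq0$, with the $j$-invariant of $f$ outside a certain finite set. Then the cover remains connected over the space of forms $b$. It thus defines a $\Fi_{24}$-cover of affine $6$-space which is branched only along $\Delta$.
\end{enumerate}
\end{maintheorem}

It is expected that every finite group is the Galois group of an unramified extension of a quadratic field. This is classical for the alternating groups and known for some other simple groups \cite{KRS}, among them the Mathieu group $M_{11}$ \cite{KNS}. We know of no such result for a large sporadic group. These groups were realized over $\QQ$ by the rigidity method, which says little about the primes that divide the group order.

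\begin{maintheorem}\label{thm:B}
There is a regular Galois extension of $\QQ(t)$ with group $\Fi_{24}$ in which every nontrivial inertia group is generated by a $3$-transposition. It has infinitely many linearly disjoint specializations $L/\QQ$ with group $\Fi_{24}$ such that $L/\QQ$ is tamely ramified, the quadratic subfield of $L$ is imaginary, and $L$ is everywhere unramified over that subfield.

In particular, infinitely many imaginary quadratic fields have an everywhere unramified extension with Galois group $\Fi_{24}'$.
\end{maintheorem}

Here is how the Fischer groups arise. The periods of our cubics lie in the $7$-ball of a lattice $\NN$, the sum of the Coxeter-Todd lattice and a hyperbolic plane. We embed $\NN$ in the Allcock lattice with a second Coxeter-Todd lattice as its complement. Unlike the loci of \cite{L}, this $7$-ball lies in no mirror. It is the fixed point set of an element of order three, and so its monodromy lies in a centralizer. By looking at the Leech cusp we identify the monodromy group as $\Fi_{24}'\wr\mu_2$.

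This does not yet give a cover of the moduli space, because the Picard-Lefschetz reflections of $\NN$ do \emph{not} extend to the Allcock lattice. The heart of the paper is the proof that they nevertheless lift to the cover. If they did not, we would obtain a connected cover of the ball quotient of degree more than $10^{48}$ which has a section near the cusp and near two modular curves. A count of automorphic forms shows that such a cover has degree less than $10^7$. The idea of bounding a degree in this way goes back to Nori's weak Lefschetz theorem \cite{Nori}, and our count is modeled on that of Aoki \cite{Aoki}.
\\

Some questions remain open. We do not know what the $306936$ objects attached to a cubic are, nor whether our cover is the largest one with its ramification. Our $\Fi_{23}$-locus has dimension $6$ and is not the $10$-dimensional one singled out in \cite{L}.

The paper has two parts. Part I is about lattices and groups. Sections \ref{sect:ball} and \ref{sect:cusp} restrict the Bimonster cover to the $7$-ball, Section \ref{sect:lefschetz} proves the degree bound, and Section \ref{sect:fischer} lifts the reflections. Part II is about cubics. Section \ref{sect:cubics} proves Theorem \ref{thm:A}, Section \ref{sect:descent} descends the cover to $\QQ$, and Section \ref{sect:unramified} proves Theorem \ref{thm:B}.

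\medskip\noindent\emph{Conventions.}
We follow \cite{L}. So $\Ecal=\ZZ[\omega]$, $\theta=\sqrt{-3}$, and an \emph{Eisenstein lattice} $\MM$ has a nondegenerate $\theta\Ecal$-valued hermitian form, linear in the first variable. We put $\MM^\vee=\{v:\la v,\MM\ra\subset\theta\Ecal\}$ and $\disc(\MM)=\MM^\vee/\MM$, and call $\MM$ \emph{unimodular} if $\MM^\vee=\MM$. An \emph{$n$-vector} is a vector of norm $\la v,v\ra=n$. If $\MM$ is Lorentzian, then $\BB(\MM)$ is its ball and $\BB(\MM)^\circ$ is the complement of the mirrors of its $3$-vectors. A form of weight $w$ is a function on the cone over the ball which is homogeneous of degree $-w$. We write $\Fb=\Fi_{24}$ and $\Fb'=\Fi_{24}'$, and $\eps$ is the element of a wreath product that exchanges the two factors.

\bigskip
\begin{center}\textbf{PART I: A FISCHER COVER OF THE COXETER-TODD BALL QUOTIENT}\end{center}

\section{A seven-ball in the Allcock ball}\label{sect:ball}

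\subsection{The lattices}
A unimodular lattice of signature $(n,1)$ is determined by $n$ (\cite{Basak}, Lemma 2.6). For $n=1$ it is the lattice $\HH$ with isotropic basis $e,e'$ and $\la e,e'\ra=\theta$. For $n=13$ it is the Allcock lattice $\LL$.

Let $J\subset\CC^6$ be spanned by $\theta^{-1}(1,1,1,1,1,1)$ and the $\xi\in\Ecal^6$ with $\sum\xi_i\in\theta\Ecal$. The \emph{Coxeter-Todd lattice} is $\KK:=\theta J$, so that $\KK^\vee=J$. We recall the following from \cite{CS}, \cite{Feit} and \cite{atlas}.
\begin{enumerate}
\item[(J1)] The form on $J$ is $\Ecal$-valued, with determinant $1$ and minimum $2$. The only other positive definite lattice of rank $6$ with an $\Ecal$-valued form of determinant $1$ is $\Ecal^6$.
\item[(J2)] The $2$-vectors of $J$ span $126$ lines. The reflections of order two in them generate $G:=\U(\KK)$, which has order $2^9\cdot3^7\cdot5\cdot7$. It is transitive on these lines, and the stabilizer of one of them is transitive on the $45$ lines perpendicular to it and on the $80$ others.
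\item[(J3)] The subgroup $S\subset G$ of determinant $1$ is a quasisimple group $6.U_4(3)$ with center $\mu_6$. It is absolutely irreducible on $\KK/2\KK=\FF_4^6$ and on $\KK/\theta\KK=\FF_3^6$.
\item[(J4)] $G$ acts on the quadratic $\FF_3$-space $\disc(\KK)=J/\theta J$ with kernel $\mu_3$, and each class of norm $-1$ contains exactly three $2$-vectors.
\end{enumerate}
In $\Orth(\disc\KK)$ the reflections in the classes of norm $-1$ generate a subgroup of index two, and so do the reflections in the classes of norm $1$. Neither subgroup contains a reflection of the other kind. The first is the image of $G$.

Let $\KK'$ be a second copy of $\KK$. Since $\disc(\KK)$ is isomorphic to its negative, we can glue $\KK$ and $\KK'$ to a unimodular lattice $\Lambda$. By (J1) it has no $3$-vectors. So it is the complex Leech lattice and $\U(\Lambda)=6.\Suz$ (\cite{A:y555}, Thm.\ 4). We put
\[
\LL=\Lambda\perp\HH,\qquad \NN:=\KK\perp\HH=\KK'^\perp ,
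\]
and let $\gamma\in\U(\Lambda)$ be the identity on $\KK$ and multiplication by $\omega$ on $\KK'$. Two vectors of $\NN^\vee=J\perp\HH$ will play a special role:
\begin{equation}\label{eqn:roots}
r_0:=\bar\omega e+e',\qquad r_1:=p+\omega e+e',\quad\text{where } p:=(1,1,-1,-1,0,0).
\end{equation}
They have norm $3$ and $1$, and define reflections in $\U(\NN)$ of order $3$ and $6$ respectively.

The reduced mirror divisor of $\BB(\LL)$ is the divisor of an automorphic form of weight $4$ (\cite{A:leech}, Thm.\ 7.1). Its cube $\Phi$ is $\U(\LL)$-invariant, since that group is generated by triflections \cite{Basak}.

\begin{lemma}\label{lemma:restriction}
\begin{enumerate}
\item[(i)] The map $\U(\NN)\to\Orth(\disc\NN)$ is onto. The elements of $\U(\NN)$ that extend to $\LL$ form a subgroup $\U'(\NN)$ of index two which meets $G$ in $S$. An extension is unique up to a power of $\gamma$ and commutes with $\gamma$.
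\item[(ii)] We have $\BB(\NN)\cap\BB(\LL)^\circ=\BB(\NN)^\circ$, and the restriction of $\Phi$ to the cone over $\BB(\NN)$ is invariant under all of $\U(\NN)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G$ and the reflection in $r_1$ supply both kinds of reflections of $\disc(\NN)=\disc(\KK)$. An element of $\U(\NN)$ extends if and only if its action on $\disc(\NN)\cong\disc(\KK')$ is induced by $\U(\KK')$. As this isomorphism changes the sign of the form, (i) follows from (J4).

Suppose that the mirror of a $3$-vector $r\in\LL$ meets $\BB(\NN)$. Then its component $r_\NN\in\NN^\vee$ has positive norm, and so its component in $\KK'^\vee$ has norm $0$ or $2$. Hence $r_\NN$ is a $3$-vector of $\NN$ or a $1$-vector of $\NN^\vee$. In the last case $\theta r_\NN$ is a $3$-vector of $\NN$. By (J4) every $1$-vector of $\NN^\vee$ arises from exactly three $r$. So the divisor of $\Phi$ on $\BB(\NN)$ is $\U(\NN)$-invariant. For a reflection $s\in G$, the quotient $s^*\Phi/\Phi$ is then a holomorphic automorphic function, hence a constant. It equals $1$ on the mirror of $s$.
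\end{proof}

\subsection{Braid groups and the Leech cusp}
For $\MM=\LL$ or $\NN$, let $\Br(\MM)$ be the orbifold fundamental group of $\PU(\MM)\bs\BB(\MM)^\circ$. Let $\Br'(\NN)\subset\Br(\NN)$ be the subgroup of index two defined by $\U'(\NN)$.

We represent the points of either ball by vectors $u+\tau e+e'$, with $u\perp\HH$ and
\[
h:=\im\tau-\la u,u\ra/(2\sqrt3)>0 .
\]
For $\lambda\in\Lambda$ and $\nu\in\Ecal$ with $\im\nu=\la\lambda,\lambda\ra/(2\sqrt3)$ we have the unitary transformation
\begin{equation}\label{eqn:heis}
(u,\tau)\mapsto(u+\lambda,\ \tau-\theta^{-1}\la u,\lambda\ra+\nu).
\end{equation}
These make up a Heisenberg group $\Hfrak(\Lambda)$, a central extension of $\Lambda$ by the group generated by $t:\tau\mapsto\tau+1$. As $\Lambda$ is unimodular, $t$ is a commutator. For a sublattice $\MM\subset\Lambda$ we write $\Hfrak(\MM)$ for its preimage. The stabilizers of the cusp $[e]$ in $\PU(\LL)$ and $\PU(\NN)$ are $\Hfrak(\Lambda)\rtimes\U(\Lambda)$ and
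\[
P:=\Hfrak(\KK)\rtimes G .
\]

If $h_1$ is the height function of a translate $e_1\notin\CC e$ of $e$, then $hh_1\le3/|\la e,e_1\ra|^2\le1$. So the horoball $\{h>1\}$ is disjoint from its other translates. As no $3$-vector is perpendicular to $e$, it follows that the horoball meets no triflection mirror. We take it as our base point. The cusp stabilizers then become subgroups of the braid groups, and $P\cap\Br'(\NN)=P':=\Hfrak(\KK)\rtimes S$.

The disk $\BB(\HH)=\{u=0\}$ is the upper half plane. The only mirrors which meet it are those of the $3$-vectors of $\HH$, and the mirror of $r_0$ meets it in $\tau=\omega$. Let $m$ be the meridian of this mirror, reached along a vertical path in $\BB(\HH)$. It lies over the triflection in $r_0$ and commutes with $\U(\Lambda)$. We regard it as an element of $\Br'(\NN)$ as well.

The elements $t$ and $m$ act on $\BB(\HH)$ as standard generators of $\mathrm{PSL}_2(\ZZ)$. So for one choice of sign, $tm^{\pm1}$ is the loop around the orbifold point of order two. Its matrix on $\HH$ has trace $0$ and determinant $\omega^{\pm1}$, and hence has square $-\omega^{\pm1}$. Since we work projectively, this means that
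\begin{equation}\label{eqn:relation}
(tm^{\pm1})^2=\zeta ,
\end{equation}
where $\zeta$ is a generator of the center $\mu_6$ of $\U(\Lambda)$. We shall often use that $1-\zeta$ is a unit of $\Ecal$.

Our starting point is the following theorem.

\begin{theorem}[Engel-Looijenga \cite{EL}, Thm.\ 1.1; Allcock-Basak \cite{AB:gen}, Thm.\ 1.5]\label{thm:EL}
The quotient of $\Br(\LL)$ by the normal subgroup generated by $m^2$ is isomorphic to $\Mb\wr\mu_2$. The group $\Br(\LL)$ is generated by the $\Hfrak(\Lambda)$-conjugates of $m$.
\end{theorem}

\section{The Leech cusp and the two Monsters}\label{sect:cusp}

\subsection{Facts about sporadic groups}
We shall use the following facts, for which we refer to \cite{atlas}, \cite{Wilson} and, for (F1), \cite{Jansen}.
\begin{enumerate}
\item[(F1)] In no characteristic does $6.\Suz$ have a nontrivial irreducible representation of degree less than $12$.
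\item[(F2)] The Sylow subgroups of $\Mb$ for the primes $2$ and $3$ have order $2^{46}$ and $3^{20}$, and no other prime divides $|\Mb|$ more than nine times. The centralizers of the elements of order $3$ are $3.\Fb'$, $3^{1+12}.2.\Suz$ and $3\times\mathrm{Th}$. Their orders have $2$-part $2^{21}$, $2^{14}$ and $2^{15}$.
\item[(F3)] We have $\Fb=\aut(\Fb')$. The centralizers in $\Fb$ of its involutions are
\[
(2\times2.\Fi_{22}).2,\quad 2^{1+12}.3U_4(3).2^2,\quad 2\times\Fi_{23},\quad(2\times2^2.U_6(2)).\Sfrak_3 .
\]
The first two belong to involutions of $\Fb'$, and only the second meets $\Fb'$ in a group of order divisible by $2^{20}$. Its quotient $2^2$ acts faithfully by outer automorphisms on $U_4(3)$. The third belongs to the $3$-transpositions and is the only one of order divisible by $3^{10}$.
\item[(F4)] Two distinct commuting $3$-transpositions are determined by their product. Their common centralizer is $2\times2.\Fi_{22}$.
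\item[(F5)] If the centralizer in $\Fb'$ of an element of order $3$ has order divisible by $35$, then it is either $3\times O_8^+(3).3$, with the element generating the first factor, or of order $2\cdot3^7\,|U_4(3)|$.
\item[(F6)] No proper subgroup of $\Fb'$, $\Fi_{23}$, $\Fi_{22}$ has order divisible by $2^{20}3^{13}$, $2^{17}3^{10}$, $2^{14}3^7$ respectively. This is read off from the lists of maximal subgroups.
\item[(F7)] The dihedral group $\mathrm{Out}(U_4(3))$ of order $8$ acts faithfully on the $3$-part $\FF_3^2$ of the Schur multiplier. So $S$ has only one nontrivial outer automorphism class that fixes its center.
\end{enumerate}

\subsection{The image of the cusp stabilizer}
Let $\phi:\Br(\LL)\to\Mb\wr\mu_2$ be the surjection of Theorem \ref{thm:EL}. Then $\phi(m)$ is an involution outside $\Mb^2$. All such involutions are conjugate, so we may assume that $\phi(m)=\eps$. The group $\Hfrak(\Lambda)\rtimes\U(\Lambda)$ is perfect. Hence $\phi$ is given on it by a pair $(\phi_1,\phi_2)$ of homomorphisms to $\Mb$. These agree on $\U(\Lambda)$, because that group commutes with $m$. Put $Q_i:=\phi_i(\Hfrak(\Lambda))$ and $t_i:=\phi_i(t)$. The relation \eqref{eqn:relation} gives
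\begin{equation}\label{eqn:zeta}
\phi_1(\zeta)=\phi_2(\zeta)=t_1t_2=t_2t_1 .
\end{equation}
Allcock \cite{A:proposal} noticed that the cusp stabilizer resembles a centralizer in the Monster. The next proposition accounts for this.

\begin{proposition}\label{prop:leech}
Up to an exchange of the indices, $t_1$ has order $2$ and $Q_1/\la t_1\ra=\Lambda/2\Lambda$, whereas $t_2$ has order $3$ and $Q_2/\la t_2\ra=\Lambda/\theta\Lambda$.
\end{proposition}
\begin{proof}
The group $Q_i$ is nilpotent, and its abelianization $Q_i/\la t_i\ra$ is a $\U(\Lambda)$-equivariant quotient of $\Lambda$. Suppose that $t_1=1$. Then $\phi_2(\zeta)=t_2$ centralizes $Q_2$. Since $1-\zeta$ is a unit, this forces $Q_2=1$. Then $\phi_1(\zeta)=1$ and so $Q_1=1$ as well. This contradicts the second assertion of Theorem \ref{thm:EL}. Hence $t_1\ne1$, and likewise $t_2\neq1$.

By (F1), a composition factor of $Q_i/\la t_i\ra$ is of the form $\Lambda/\mathfrak p\Lambda$ for a prime $\mathfrak p$ of $\Ecal$. By (F2), only $\Lambda/2\Lambda$ and $\Lambda/\theta\Lambda$ can occur, each at most once. They cannot both occur, for no element of order $3$ centralizes a group of order $2^{24}$. So each $Q_i$ is of one of the two stated types. The element $\zeta$ acts with order $3$ on $\Lambda/2\Lambda$ and with order $2$ on $\Lambda/\theta\Lambda$. In view of \eqref{eqn:zeta}, the two types must then differ.
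\end{proof}

The element $\bar\gamma:=\phi_i(\gamma)$ acts nontrivially on $\Lambda/2\Lambda$ and on $\Lambda/\theta\Lambda$. So it has order $3$ and does not lie in $Q_2$. It centralizes the group $\phi_1(\Hfrak(\KK))$ of order $2^{13}$, and also the image of the centralizer of $\gamma$ in $\U(\Lambda)$, which normalizes that group and has $U_4(3)$ as a composition factor. As $2^7$ divides $|U_4(3)|$, the centralizer of $\bar\gamma$ has order divisible by $2^{20}$. By (F2) it is $3.\Fb'$.

By Lemma \ref{lemma:restriction}, the orbifold fundamental group of $\BB(\NN)^\circ$ modulo its stabilizer in $\PU(\LL)$ is a central extension of $\Br'(\NN)$ by $\la\gamma\ra$. It maps to the centralizer of $\gamma$ in $\Br(\LL)$. So $\phi$ induces a homomorphism
\[
\phi:\Br'(\NN)\to\Fb'\wr\mu_2 .
\]
From now on $\phi$, $\phi_i$ and $t_i$ refer to this homomorphism. The center of $S$ maps onto the group $\la t_1t_2\ra$ of order $6$. So $S$ embeds in $\Fb'$ and we identify it with its image. The groups $R_i:=\phi_i(\Hfrak(\KK))$ are extensions of $\KK/2\KK$ by $\la t_1\ra$ and of $\KK/\theta\KK$ by $\la t_2\ra$. Hence
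\begin{equation}\label{eqn:orders}
|R_1S|=2^{12}|S|,\qquad|R_2S|=3^6|S|,\qquad|S|=2^8\cdot3^7\cdot5\cdot7 .
\end{equation}

\begin{corollary}\label{cor:onto}
The groups $R_1S$ and $R_2S$ generate $\Fb'$, and $\phi$ maps the group generated by $P'$ and $m$ onto $\Fb'\wr\mu_2$.
\end{corollary}
\begin{proof}
The first assertion follows from \eqref{eqn:orders} and (F6). Since $\phi(m)=\eps$, the part of the image that lies in $\Fb'\times\Fb'$ then maps onto both factors. It contains $(t_1,t_2)$ and so is not the graph of an automorphism. As $\Fb'$ is simple, it is all of $\Fb'\times\Fb'$.
\end{proof}

\subsection{Reflections and $3$-transpositions}
A reflection of $G$ does not lie in $\Br'(\NN)$. As far as the cusp is concerned, it has nevertheless a natural image.

\begin{proposition}\label{prop:transposition}
For a reflection $s\in G$ there is a unique $d\in\Fb$ such that $\phi_i(sxs)=d\phi_i(x)d^{-1}$ for all $x\in P'$ and $i=1,2$. It is a $3$-transposition. The assignment $s\mapsto d$ extends $\phi_1$ and $\phi_2$ to $P$ and identifies $G$ with the centralizer $C_\Fb(\zeta)$.
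\end{proposition}
\begin{proof}
We first check that $s$ acts on $R_1$. The kernel of $\Hfrak(\KK)\to R_1$ defines a $\zeta$-invariant splitting over $2\KK$ of the central extension $\Hfrak(\KK)/\la t^2\ra$. Two such splittings differ by a $\zeta$-invariant homomorphism $2\KK\to\ZZ/2$, which is zero. So this kernel is $s$-invariant. The same argument applies to $R_2$.

By \eqref{eqn:orders}, $C_\Fb(t_1)$ is the second group of (F3), and the perfect group $R_1S$ is its commutator subgroup. The centralizer of $t_2$ in $R_1S$ is $S$. By the Frattini argument, the normalizer of $\la t_2\ra$ in $C_\Fb(t_1)$ is therefore $S.2^2$. It contains $C_\Fb(\zeta)$ with index at most two. By Schur's lemma $s$ does not act on $S$ as an inner automorphism. So (F7) shows that $C_\Fb(\zeta)=S.2$ and that this group contains an element $d$ which acts on $S$ as $s$ does.

This $d$ normalizes $R_1=O_2(C_\Fb(t_1))$. Since $t_2$ lies in the perfect group $S$, it follows from (F5) and \eqref{eqn:orders} that $C_{\Fb'}(t_2)=R_2S$. So $d$ also normalizes $R_2=O_3(R_2S)$.

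The automorphism $d^{-1}s$ of $R_i$ commutes with $S$ and fixes $t_i$. By (J3) it acts on $\KK/2\KK$ and $\KK/\theta\KK$ by scalars. As $\zeta$ generates $\FF_4^\times\times\FF_3^\times$, we can make both scalars $1$ by multiplying $d$ with a power of $\zeta$. Then $d^{-1}s$ differs from the identity by a $\zeta$-invariant homomorphism $R_i/\la t_i\ra\to\la t_i\ra$, which is trivial. So $d$ is as required.

By Corollary \ref{cor:onto}, $d$ is unique and $d^2=1$. If $s$ is the reflection in $v$, then $d$ centralizes $\phi_2\big(\Hfrak(\KK\cap v^\perp)\rtimes C_S(s)\big)$. This group has order $3^5|S|/126$, which is divisible by $3^{10}$. So $d$ is a $3$-transposition by (F3).
\end{proof}

\section{A weak Lefschetz theorem}\label{sect:lefschetz}

\subsection{Multiplicities of invariant theta divisors}
Put $E=\CC/\Ecal$ and $A=\CC^6/J$. We identify divisor classes on $A$ and its subtori with hermitian forms, normalized so that the form $|\xi|^2$ has degree $1$ on $E$. The standard form of $\CC^6$ is then a principal polarization $\Theta$ of $A$. Let $q\in A$ be the point $\theta^{-1}p$, with $p$ as in \eqref{eqn:roots}.

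\begin{lemma}\label{lemma:theta}
If $D$ is a $G$-invariant effective divisor on $A$ of class $k\Theta$, then
\[
2\mult_0D+\mult_qD\le\big(8+\tfrac{55}{84}\big)k .
\]
\end{lemma}
\begin{proof}
Consider the flag of subtori $A=A_6\supset A_5\supset A_4\supset A_3\ni0,q$ whose tangent spaces are successively defined by the linear forms
\[
\xi_5-\xi_6,\qquad\theta\xi_5,\qquad\theta^{-1}(\xi_1+\xi_2+\xi_3+\xi_4).
\]
Each of these forms $\ell$ maps the lattice of the torus $A_i$ on which it is defined onto $\Ecal$. So the class of $A_{i-1}$ in $A_i$ is $|\ell|^2$. Its trace with respect to $\Theta$ is $2$, $\frac32$, $\frac43$ for $i=6,5,4$.

Under the stabilizer of $A_6\supset\dots\supset A_i$ in $G$, the subtorus $A_{i-1}$ has at least $126$, $40$, $27$ conjugates respectively. The first two numbers come from (J2): the $80$ mirrors that are not perpendicular to a given one meet it in pairs. The last comes from the diagonal matrices in $\mu_3^4$ of determinant $1$.

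Put $D_6=D$. Write $D_i=m_iA_{i-1}+D_i'$ with $A_{i-1}\not\subset D_i'$, and let $D_{i-1}$ be the restriction of $D'_i$ to $A_{i-1}$. As $A_{i-1}$ has trivial normal bundle, $D_{i-1}$ has again class $k\Theta$. It is invariant under the stabilizer of the flag so far. So $D_i$ contains all the conjugates of $A_{i-1}$ with multiplicity $m_i$. An effective divisor has nonnegative trace, and hence
\[
m_6\le\frac{6k}{126\cdot2},\qquad m_5\le\frac{5k}{40\cdot\frac32},\qquad m_4\le\frac{4k}{27\cdot\frac43}.
\]
Thus $m_6+m_5+m_4\le\frac{55}{252}k$, so that $\mult_xD\le\frac{55}{252}k+\mult_xD_3$ for $x\in A_3$. It remains to show that $2\mult_0D_3+\mult_qD_3\le8k$.

We have $A_3=\{\xi\in E^4:\sum\xi_i=0\}$. Write $E$ as $y^2=x^3+1$. Then $A_3/\Sfrak_4$ is the projective space of the functions $a_0+a_2x+a_3y+a_4x^2$, and the hyperplane class pulls back to $\Theta$. So $24D_3$ is defined by a form of degree $24k$ in $(a_0,a_2,a_3,a_4)$.

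The point $0$ corresponds to the function $1$. If we put $a_0=1$, then the initial forms of $a_2,a_3,a_4$ at $0$ are nonzero multiples of the elementary symmetric functions of degree $2,3,4$.

The point $q$ corresponds to the function $x^2$. Put $a_4=1$ and let $x_1,x_2$ and $x_3,x_4$ be the $x$-coordinates of the zeros near $(0,1)$ and $(0,-1)$. The initial forms of $a_2$, $a_0+a_3$, $a_0-a_3$ at $q$ are $-(x_1+x_2)$, $x_1x_2$, $x_3x_4$, on the space where $x_1+x_2=x_3+x_4$.

At both points the initial forms are algebraically independent, so that the multiplicity of a form is the smallest multiplicity of its monomials. The variables $a_0,a_2,a_3,a_4$ have multiplicities $0,2,3,4$ at $0$ and $2,1,2,0$ at $q$. So $2\mult_0+\mult_q$ takes on them the values $2,5,8,8$, and the inequality follows.
\end{proof}

\subsection{The index bound}
The $2$-vectors
\[
(1,-1,0,0,0,0),\qquad\theta^{-1}(1,\omega,1,\omega,1,\omega),\qquad(0,0,1,-1,0,0)
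\]
are perpendicular to $p$, and their reflections generate a subgroup $\Sigma\cong\Sfrak_4$ of $G$.

\begin{proposition}\label{prop:index}
A subgroup $\Pi\subset\Br(\NN)$ of finite index which contains $P$ and the centralizer of $\Sigma$ has index less than $10^7$.
\end{proposition}
\begin{proof}
Let $N$ be the index. Normalize the Baily-Borel compactification of $\PU(\NN)\bs\BB(\NN)$ in the cover defined by $\Pi$. For sufficiently divisible $w$, let $M_w$ be the space of sections on this variety of the automorphic line bundle of weight $w$, which is ample. An element of $M_w$ is a $\Pi$-invariant form of weight $w$ over the universal cover of $\BB(\NN)^\circ$ which is locally bounded over $\BB(\NN)$. We estimate $\dim M_w$ in two ways.

\emph{Lower bound.} The Chern form of weight $1$ is $c_1=\frac1{2\pi i}\partial\bar\partial\log h$. By Riemann-Roch and \cite{Mumford}, $\dim M_w$ is asymptotic to $Nw^7$ times the integral of $c_1^7/7!$ over the ball quotient. This integral is at least the integral over $P\bs\{h>1\}$. The substitution $u=\theta\xi$ identifies $\CC^6/\KK$ with $A$ and $\la u,u\ra$ with $3\Theta$, and
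\[
\frac{c_1^7}{7!}=\frac{d\,\mathrm{Re}\,\tau\wedge dh}{4\pi h^2}\wedge\frac{(3\Theta)^6}{6!\,(4\pi h)^6}.
\]
It follows that
\begin{equation}\label{eqn:lower}
\dim M_w\ge(1+o(1))\,N\,\frac{3^6}{7|G|}\Big(\frac w{4\pi}\Big)^7 .
\end{equation}

\emph{Upper bound.} Since $P\subset\Pi$, a nonzero $\psi\in M_w$ has on the horoball an expansion $\sum_{n\ge0}\vartheta_n(u)e^{2\pi in\tau}$. By \eqref{eqn:heis}, $\vartheta_n$ is a $G$-invariant theta function on $A$ of class $3n\Theta$. Let $n$ be the first index with $\vartheta_n\neq0$. We claim that
\begin{equation}\label{eqn:mult}
\mult_0\vartheta_n\ge12n-w,\qquad\mult_q\vartheta_n\ge6n-w .
\end{equation}

Let $(u_0,r,l)$ be $(0,r_0,3)$ or $(p,r_1,6)$. The plane spanned by $e$ and $r$ defines the disk $C=\{u=u_0\}$. Its orthogonal complement consists of the vectors
\[
v^\sharp:=v-\theta^{-1}\la v,u_0\ra e\qquad(v\in\CC^6).
\]
The disk $C$ is a half plane on which $h$ is the imaginary part. The reflection of order $l$ in $r$ acts on it as a rotation about a point of height $\la r,r\ra/(2\sqrt3)=\frac12\tan(\pi/l)$. So this reflection and $t$ generate a group $\Gamma_l$ which acts on $C$ as the $(2,l,\infty)$ triangle group and fixes every $v^\sharp$.

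A $3$-vector $\lambda+ae+a'e'$ of $\NN$ has normal component $(\lambda-a'u_0)^\sharp$. The norm of $\lambda-a'u_0\in J$ is congruent to $0$ or $1$ modulo $3$. By (J1) it is therefore zero or at least $3$. If the mirror of the $3$-vector meets $C$, then this norm is less than $3$ and hence zero. So the triflection mirrors which meet $C$ are perpendicular to $C$, and at most one of them passes through any point of $C$.

The group $\Sigma$ fixes $e$ and $r$. So the orbifold fundamental group of $\Gamma_l\bs(C\cap\BB(\NN)^\circ)$ maps to the centralizer of $\Sigma$, and hence to $\Pi$. Therefore $\psi$ continues from the horoball to a single-valued $\Gamma_l$-invariant form near $C\cap\BB(\NN)^\circ$. At any other point of $C$ the local fundamental group is generated by a loop in $C$. So $\psi$ is single-valued there as well and, being bounded, it is holomorphic.

Now expand $\psi$ as a power series in $v^\sharp$. The coefficients of degree $j$ are holomorphic modular forms of weight $w+j$ for the triangle group, with a unitary character. By the valence formula, a nonzero one vanishes at the cusp to order at most $(w+j)(\frac14-\frac1{2l})$. On the other hand, the first term of $\psi(u_0+\tau e+e'+v^\sharp)$ is
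\[
\vartheta_n(u_0+v)\,e^{-2\pi in\la v,u_0\ra/\theta}\,e^{2\pi in\tau}.
\]
So if $j$ is the multiplicity of $\vartheta_n$ at $u_0$, then some coefficient of degree $j$ has order exactly $n$. This proves \eqref{eqn:mult}.

Lemma \ref{lemma:theta} with $k=3n$ now gives $30n-3w\le(24+\frac{55}{28})n$. So $n\le\frac{84}{113}w<\frac34w$, and $\psi$ is determined by the $\vartheta_n$ with $n<\frac34w$. The invariant theta functions of index $n$ form a space of dimension $(1+o(1))(3n)^6/|G|$. Hence
\[
\dim M_w\le(1+o(1))\,\frac{3^6}{7|G|}\Big(\frac{3w}4\Big)^7 .
\]
Comparison with \eqref{eqn:lower} yields $N\le(3\pi)^7<10^7$.
\end{proof}

\section{The Fischer cover}\label{sect:fischer}
Let $\Fcal\subset\Fb\wr\mu_2$ be the subgroup of index two generated by $\Fb'\wr\mu_2$ and the diagonal of $\Fb\times\Fb$.

\begin{theorem}\label{thm:extension}
The homomorphism $\phi$ extends to a surjection $\phi:\Br(\NN)\to\Fcal$ which takes each reflection $s\in G$ to the pair $(d,d)$ of $3$-transpositions of Proposition \ref{prop:transposition}. Its composite with $\Fcal\to\mu_2$ is the monodromy of $\sqrt\Phi$.
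\end{theorem}
\begin{proof}
Take $s\in\Sigma$ and write $d$ also for $(d,d)$. Define a second homomorphism on $\Br'(\NN)$ by $\phi^s(x):=d\,\phi(sxs)\,d$, and let $\Pi'$ be the subgroup on which $\phi=\phi^s$. We must show that $\Pi'=\Br'(\NN)$. This subgroup has finite index, is normalized by $s$, and contains $P'$ and $m$.

We claim that $\Pi:=\Pi'\la s\ra$ contains the centralizer of $\Sigma$. Regard $\Sigma$ also as a subgroup of $\Fb$. An element of $\Fb$ which centralizes the alternating subgroup $\Sigma\cap S$ preserves by (F4) each pair of commuting transpositions of $\Sigma$. So it normalizes $\Sigma$, and then it centralizes $\Sigma$. Now let $x\in\Br(\NN)$ centralize $\Sigma$, and let $x'$ be the one of $x$ and $xs$ which lies in $\Br'(\NN)$. Both components of $\phi(x')$ act on $\Sigma\cap S$ as $1$ or $d$ does. Hence they commute with $d$. As $x'$ commutes with $s$, it follows that $x'\in\Pi'$.

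By Proposition \ref{prop:index}, $\Pi'$ has then index less than $10^7$ in $\Br'(\NN)$. By Corollary \ref{cor:onto}, the image of $(\phi,\phi^s)$ contains the diagonal of $(\Fb'\wr\mu_2)^2$. So this image consists of the pairs that are congruent modulo some normal subgroup of $\Fb'\wr\mu_2$, and the index of $\Pi'$ is the order of that subgroup. A nontrivial normal subgroup has order at least $|\Fb'|^2>10^{48}$. Hence $\Pi'=\Br'(\NN)$.

The form $\sqrt\Phi$ has weight $6$, and so its monodromy is a sign character of $\Br(\LL)$. It takes the value $-1$ on $m$ and is therefore the character defined by $\Mb\wr\mu_2\to\mu_2$. By Lemma \ref{lemma:restriction}, $\sqrt\Phi$ also defines a character of $\Br(\NN)$. This is trivial on $s$, because $s$ fixes a vector over the horoball. The last assertion follows.
\end{proof}

We denote by $\Br^+(\NN)$ the kernel of this sign character and by $\phi_1:\Br^+(\NN)\to\Fb$ the first component of $\phi$. Let $v_1,v_2$ be perpendicular $2$-vectors of $J$ and let $d_1,d_2$ be the associated $3$-transpositions. Let $\BB_1\subset\BB(\NN)$ be the subball perpendicular to $v_1$, and $\BB_2$ the one perpendicular to both.

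\begin{corollary}\label{cor:tower}
For $j=1,2$, let $\Xi_j\subset\Br(\NN)$ be the stabilizer of the lift of $\BB_j\cap\BB(\NN)^\circ$ which meets the base horoball. Then $\phi_1(\Xi_j\cap\Br^+(\NN))$ contains the centralizer of $d_1,\dots,d_j$ in $\Fb$.
\end{corollary}
\begin{proof}
Let $\KK_j\subset\KK$ be the orthogonal complement of $v_1,\dots,v_j$ and let $G_j\subset G$ be the centralizer of their reflections. By (J2), $|G_1|=2^8\cdot3^5\cdot5$ and $|G_2|=2^8\cdot3^3$. The group $\Xi_j$ contains $m$ and $\Hfrak(\KK_j)\rtimes G_j$. So the group in question contains the images of $\Hfrak(\KK_j)\rtimes G_j$ under both $\phi_1$ and $\phi_2$. These have order $4^{6-j}|G_j|$ and $3^{6-j}|G_j|$, and they contain and centralize $d_1,\dots,d_j$. Modulo these involutions they generate a subgroup of $\Fi_{23}$ of order divisible by $2^{17}3^{10}$, resp.\ a subgroup of $\Fi_{22}$ of order divisible by $2^{14}3^7$. Now apply (F6).
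\end{proof}

\bigskip
\begin{center}\textbf{PART II: CUBIC FOURFOLDS AND NUMBER FIELDS}\end{center}

\section{The moduli space as a seven-ball quotient}\label{sect:cubics}

\subsection{The period map}
A form $F\in\Vcal$ is singular at a fixed point of $\sigma$ if and only if $c\disc f\disc g=0$. Let $\Delta$ be the closure of the set of forms that are singular at some other point. An invariant monomial of degree $3k$ is a product of invariant cubic monomials, and so $\Vcal$ embeds $\PP^5/\la\sigma\ra$ in $\PP^{20}$. Hence $\Delta$ is the cone over a dual variety, and is irreducible.

Let $X$ be the fourfold defined by some $F\in\Vcal^\circ$. The line $H^{3,1}(X)$ is spanned by the residue of $\Omega/F^2$, where $\Omega$ is the standard $5$-form, and $\sigma$ acts on it through $\det\sigma=\omega$. The fixed point set of $\sigma$ in $X$ consists of a genus one curve and three points. The Lefschetz formula then shows that the invariant part of $H^4(X;\ZZ)$ has rank $7$. Its orthogonal complement is even and of signature $(14,2)$. So it is an Eisenstein lattice $\TT$ of signature $(7,1)$ for the form
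\[
\la v,v'\ra=\textstyle\sum_{j=0}^2(v\cdot\omega^jv')\,\omega^j .
\]
Here $\omega$ acts as the one of $\sigma^{\pm1}$ for which $H^{3,1}(X)$ is a point of $\BB(\TT)$. Since $H^4(X;\ZZ)$ is unimodular, its orthogonal projection is $\TT^\vee$, and $\disc(\TT)$ is an $\Ecal/\theta\Ecal$-vector space of dimension at most $7$.

Let $\Gamma$ be the image in $\U(\TT)$ of the isometries of $H^4(X;\ZZ)$ that commute with $\sigma$ and fix the square of the hyperplane class. It contains the kernel of $\U(\TT)\to\Orth(\disc\TT)$. The Torelli theorem for cubic fourfolds (\cite{Voisin}, \cite{L:four}) gives the following.

\begin{theorem}[Yu-Zheng \cite{YZ}, Thm.\ 1.1]\label{thm:YZ}
The period map identifies the set of $F\in\Vcal$ with at worst $ADE$ singularities, taken modulo $\GL_3\times\GL_2\times\GL_1$, with a Zariski open subset of $\Gamma\bs\BB(\TT)$. The period of a smooth cubic lies in $\BB(\TT)^\circ$.
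\end{theorem}

We also recall that the residue of $\Omega/F^2$ remains a generator of the Hodge line bundle at the cubics with $ADE$ singularities.

\subsection{The cubics with three $E_6$ singularities}
The $\ZZ$-lattice underlying $\TT$ was determined in \cite{BCS} and \cite{BG}. We identify $\TT$ by means of a degeneration that we need anyway. For $\alpha(4\alpha^3+27\beta^2)\ne0$, put
\[
F_{\alpha,\beta}:=(x_0^3+\alpha x_0x_2^2+\beta x_2^3-x_1^2x_2)+y_0^3+y_1^3+z^3-3zx_0y_0 .
\]
This form is invariant under the transformation $\kappa:(x_1,y_1)\mapsto(-x_1,\omega y_1)$.

\begin{proposition}\label{prop:E6}
The cubic $F_{\alpha,\beta}$ has exactly three singular points. They are of type $E_6$, and varying $b$ gives a semi-universal deformation of each. There is an isomorphism $\TT\cong\NN$ under which
\begin{enumerate}
\item[(i)] the periods of the $F_{\alpha,\beta}$ fill an open subset of $\BB(\HH)$,
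\item[(ii)] the local monodromy group at $F_{\alpha,\beta}$ is a reflection subgroup $W\cong W(E_6)$ of $G$,
\item[(iii)] the element of $\PU(\NN)$ defined by $\kappa$ is, modulo $W$, a generator of $\mu_6\subset G$.
\end{enumerate}
\end{proposition}
\begin{proof}
With $u_j=x_0+\omega^jy_0+\omega^{-j}z$ we have
\[
F_{\alpha,\beta}=u_0u_1u_2+y_1^3+x_2(\alpha x_0x_2+\beta x_2^2-x_1^2).
\]
Its singular points are the three points where $x_1$, $x_2$, $y_1$ and two of the $u_j$ vanish. They are permuted by $\sigma$. Each is $\kappa$-equivariantly isomorphic to the $E_6$ singularity $u_1u_2+x_2^2+x_1^4+y_1^3$. In the chart $x_0=1$ its local algebra has the basis $1,x_1,x_2,y_1,x_1y_1,x_2y_1$, and $y_0$ and $z$ are nonzero constants in it. So the six monomials $zx_iy_j$ also give a basis. This proves the first assertions.

The three vanishing lattices are mutually perpendicular and permuted by $\sigma$. So the projection of one of them spans a copy of $\Ecal\otimes E_6$ in $\TT^\vee$. The local monodromy group is the Weyl group $W$ of this copy, and the period of $F_{\alpha,\beta}$ lies in the disk perpendicular to it. Since the $j$-invariant of $f$ varies, these periods fill an open subset of that disk.

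As an automorphism of the singularity, $\kappa$ is a square. The squares in $\Orth(E_6)=\pm W$ lie in $W$. So modulo $W$, we may assume that $\kappa$ acts trivially on $\Ecal\otimes E_6$. On the periods, and hence on the orthogonal complement of $\Ecal\otimes E_6$, it acts as $(\det\kappa)^{\pm1}$, which is a primitive sixth root of unity.

The existence of $\kappa^3$ shows that the primitive hull $J'$ of $\Ecal\otimes E_6$ becomes an orthogonal summand of $\TT^\vee$ after localization at $\theta$. The form on $\TT^\vee$ is $\Ecal$-valued, and the cokernel of its Gram matrix is $\theta^{-1}\TT/\TT^\vee$. This is a nonzero module which is killed by $\theta$. For $\Ecal\otimes E_6$ the cokernel is $\Ecal/3\Ecal$. So $J'$ is a proper overlattice of $\Ecal\otimes E_6$ and has determinant $1$. Since $W$ does not embed in $\U(\Ecal^6)=\mu_6\wr\Sfrak_6$, (J1) shows that $J'\cong J$.

Thus $\TT^\vee=J'\perp\HH'$ with $\HH'$ of signature $(1,1)$. The cokernel of the Gram matrix of $\HH'$ is nonzero and killed by $\theta$, and its order is the square of an integer. So it is $(\Ecal/\theta\Ecal)^2$, and $\HH'\cong\HH$. Hence $\TT\cong\NN$, and (i), (ii) and (iii) hold.
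\end{proof}

In particular, $\Delta$ is a hypersurface whose general member has three nodes. For general $(\alpha,\beta)$ the period of $F_{\alpha,\beta}$ lies in $\BB(\HH)\cap\BB(\NN)^\circ$. This set is connected and is pointwise fixed by $G$. So up to conjugation, (ii) and (iii) also hold in $\Br(\NN)$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\rho:\pi_1(\Vcal^\circ)\to\Fcal$ be the composite of $\phi$ with the homomorphism induced by the period map. By Theorem \ref{thm:YZ}, the image of $\pi_1(\Vcal^\circ)$ in $\Br(\NN)$ is the preimage of $\mathrm P\Gamma$. So it contains the kernel $\Br_0$ of $\Br(\NN)\to\mathrm{PO}(\disc\NN)$. This is a normal subgroup of index less than $10^8$ which contains $m$. Hence the image of $\rho$ contains $\Fb'\wr\mu_2$. By Proposition \ref{prop:E6} and Theorem \ref{thm:extension}, a meridian of $\Delta$ maps to a pair of $3$-transpositions. So $\rho$ is onto.

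We next identify the sign character. Evaluating $\Phi$ on the residue of $\Omega/F^2$ gives a nowhere zero function $\Phi(F)$ on $\Vcal^\circ$. It has a nonzero limit at a general point of $\Delta$, and $\Phi(F\circ a)=\det(a)^{12}\Phi(F)$ for $a\in\GL_3\times\GL_2\times\GL_1$. The function $(\disc f)(\disc g)^2c^4$ has the same properties. The meridian of $\Delta$ and the loops in the three general linear groups span $H_1(\Vcal^\circ;\QQ)\cong\QQ^4$. So the two functions have the same winding numbers, and $\sqrt\Phi$ has the monodromy of $\sqrt{\disc f}$. The first component of $\rho$ is therefore a surjection $\pi_1(\tilde\Vcal^\circ)\to\Fb$. This defines the cover and proves (i).

For (ii), take $v_1$ and $v_2$ to be perpendicular roots of $W$. Near $F_{\alpha,\beta}$ we see that $\BB_1$ corresponds to $\Delta$ and $\BB_2$ to a component of the locus with six nodes. Their inertia groups are $\la d_1\ra$ and $\la d_1,d_2\ra$. The fibers of the period map are orbits of a connected group, so the decomposition groups can be computed on the ball quotient. They contain $\phi_1(\Xi_j\cap\Br^+(\NN)\cap\Br_0)$. By Corollary \ref{cor:tower} this group contains a normal subgroup of index less than $10^8$ of the centralizer of $d_1,\dots,d_j$. As $|\Fi_{22}|>10^8$, that subgroup and the inertia group generate the centralizer. On the other hand, a decomposition group normalizes the inertia group. This proves (ii).

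The map which forgets $b$ is a locally trivial fibration over a dense Zariski open set that is invariant under $\GL_3\times\GL_2\times\GL_1$. This excludes only finitely many values of the $j$-invariant of $f$. The monodromy group of a fiber is then a normal subgroup of $\Fb$ which contains a $3$-transposition. This proves (iii).
\end{proof}

\section{Descent to the rational numbers}\label{sect:descent}

\begin{proposition}\label{prop:descent}
The homomorphism $\rho$ extends to a homomorphism from the \'etale fundamental group of $\Vcal^\circ_\QQ$ to $\Fb\wr\mu_2$. So for some $c_0\in\QQ^\times$, the cover of Theorem \ref{thm:A} and its $\Fb$-action are defined over $\QQ$, with base the double cover $\sqrt{c_0\disc f}$ of $\Vcal^\circ_\QQ$.
\end{proposition}
\begin{proof}
It suffices to show that the $\Fcal$-cover of $\Vcal^\circ$ is isomorphic to its conjugate under every $\eta\in\aut(\CC)$. For then the arithmetic fundamental group acts by conjugation on the subgroup $\Fb'\times\Fb'$ of $\Fcal$, and $\aut(\Fb'\times\Fb')=\Fb\wr\mu_2$.

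Let $\MM$ be a Lorentzian Eisenstein lattice. A point of $\BB(\MM)$ makes $(\MM\otimes\mathbb R)/\MM$ a polarized abelian variety with $\mu_3$-action: reverse the complex structure on the negative line. The ball quotient is a connected component of the coarse moduli space of such objects. If we regard $\mu_3$ as a group scheme over $\QQ$, then $\eta$ acts on this moduli space. It preserves the signature and the degree of the polarization. Primitive positive definite sublattices perpendicular to the point correspond to the invariant abelian subvarieties on whose Lie algebra $\mu_3$ acts by its tautological character. These are isogenous to powers of the curve $y^2=x^3+1$, and $\eta$ replaces the lattice of such a subvariety by an isomorphic or a complex conjugate one.

\emph{Step 1: the period map $\Vcal^\circ\to\Ycal:=\U(\NN)\bs\BB(\NN)$ commutes with $\eta$.} We use an argument of Deligne \cite{Deligne}. Let $\Acal$ be the abelian scheme over $\Vcal^\circ$ whose first homology is the local system $\TT$; it is algebraic by Borel's theorem. The family of cubics and its $\mu_3$-action are defined over $\QQ$. So $\Acal$ and $\Acal^\eta$ have $\mu_3$-isomorphic $\ell$-adic homology sheaves for every $\ell$. As the monodromy on $\TT$ is absolutely irreducible, the $\Ecal$-linear maps of local systems $H_1(\Acal)\to H_1(\Acal^\eta)$ form a free $\Ecal$-module of rank one. A generator is an isomorphism at every $\ell$, and hence an isomorphism. It multiplies the hermitian form by a scalar, and this scalar is $1$ because the determinants and the signatures agree. By the theorem of the fixed part it has a single Hodge type on each eigenspace of $\mu_3$, and this type is $(0,0)$ because the Hodge numbers agree. So $\Acal\cong\Acal^\eta$. In particular $\eta$ preserves $\Ycal$.

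\emph{Step 2: $\eta$ lifts to the Bimonster cover.} Since $\LL$ is unique, $\eta$ preserves $\Xcal=\U(\LL)\bs\BB(\LL)$. It also preserves the mirror divisor $D$, which is defined by the presence of a subvariety whose lattice is spanned by a $3$-vector. This $D$ is the only divisor in the orbifold locus of $\Xcal$ (\cite{EL}, \S1.1). By purity of the branch locus, the Bimonster cover $\hat\Xcal$ is then the largest finite normal cover of $\Xcal$ which in codimension one ramifies only over $D$, and there with index at most two. So $\eta$ lifts to $\hat\Xcal$.

\emph{Step 3: conclusion.} By Lemma \ref{lemma:restriction}, all the gluings of $\NN$ to $\KK'$ are equivalent. So $\Ycal':=\U'(\NN)\bs\BB(\NN)$ parametrizes the members of $\Xcal$ together with a subvariety of type $\KK$ whose complement lies in $\Ycal$. Since $\KK$ is isomorphic to its complex conjugate, $\eta$ acts on the diagram $\Ycal\leftarrow\Ycal'\to\Xcal$. The second map is birational onto its image. After composition with a covering transformation, the lift of $\eta$ preserves a given irreducible component of the preimage in $\hat\Xcal$ of this image. The Galois group of that component over $\Ycal'$ is an extension of $\Fb'\wr\mu_2$ by its largest normal $3$-subgroup. Its quotient by this subgroup is the $\Fcal$-cover of $\Ycal$. So $\eta$ lifts to the latter, and Step 1 finishes the proof.
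\end{proof}

\section{Unramified extensions of quadratic fields}\label{sect:unramified}
In order to control the primes of bad reduction, we need one fiber on which the Galois action is known. The cubics with three $E_6$ singularities provide it.

\begin{proposition}\label{prop:point}
There is a geometrically connected normal $\Fb$-cover $Z\to\AA^6$ over $\QQ$, branched along a hypersurface $\Delta$ whose meridians map to $3$-transpositions, with the following property. There is a smooth point $o\in Z(\QQ(\omega))$ and an involution $\iota\in\Fb\smallsetminus\Fb'$ such that the conjugate of $o$ is $\iota o$.
\end{proposition}
\begin{proof}
For $\beta=\alpha$ the discriminant of the ternary part of $F_{\alpha,\beta}$ is a constant multiple of $\alpha^2(4\alpha+27)$. So we can choose a general $\alpha=\beta\in\QQ$ for which $c_0\disc f$ is a square. Multiply the coefficients of $x_1^2x_2$ and $y_1^3$ by a parameter $\lambda$, and let $b$ vary. This multiplies $\disc f$ by $\lambda^6$. So Proposition \ref{prop:descent} gives a normal $\Fb$-cover of $\GG_m\times\AA^6$ over $\QQ$ which is branched along $\Delta$. By Theorem \ref{thm:A} it is geometrically connected for every $\lambda$.

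Along the section $b=-3x_0y_0$, this cover is by Proposition \ref{prop:E6} locally the product of a disk with $\CC^6\to\CC^6/W$. So it is smooth there, and the reduced preimage of the section is an \'etale cover of $\GG_m$ with fiber $\Fb/W$. The group $W$ has trivial center and no outer automorphisms, so that $N_\Fb(W)/W=C_\Fb(W)$. The monodromy of this \'etale cover is therefore a homomorphism
\[
\delta:\pi_1(\GG_{m,\QQ},1)=\hat\ZZ(1)\rtimes\Gal(\bar\QQ/\QQ)\to C_\Fb(W).
\]

A loop in $\lambda$ induces $\kappa^{\pm1}$, and so $\delta$ maps $\hat\ZZ(1)$ onto $\mu_6=\la\zeta\ra$. Hence $\delta$ maps $\Gal(\bar\QQ/\QQ(\omega))$ to the centralizer of $W$ in $C_\Fb(\zeta)=G$. By Schur's lemma this centralizer is $\mu_6$. Complex conjugation maps to an involution $\iota$ which inverts $\zeta$. So the image of $\delta$ is $\mu_6\rtimes\la\iota\ra$, and the Galois action over $\lambda=1$ is given by a class in $H^1(\QQ,\mu_6)=\QQ^\times/\QQ^{\times6}$. Passing to another $\lambda\in\QQ^\times$ multiplies this class by $\lambda^{\pm1}$.

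Choose $\lambda$ so that the class is trivial, and let $Z$ be the cover of $\{\lambda\}\times\AA^6$. Then the Galois group acts on a suitable point $o$ with stabilizer $W$ through $\Gal(\QQ(\omega)/\QQ)\cong\la\iota\ra$. If $\iota\in\Fb'$, then we multiply it by a reflection of $W$, which commutes with $\iota$ and fixes $o$.
\end{proof}

The rest is a specialization argument of the kind used in \cite{KRS} and \cite{KNS}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\chi:\Gal(\bar\QQ/\QQ)\to\la\iota\ra\subset\Fb$ be the character of $\QQ(\omega)$ and let $Z^\chi\to\AA^6$ be the twist of $Z$ by $\chi$. Then $o$ is a smooth rational point of $Z^\chi$. For a field $k\supset\QQ$, a $k$-point of $\AA^6\smallsetminus\Delta$ lifts to $Z^\chi(k)$ if and only if the Galois action on its fiber in $Z$ is conjugate to $\chi$.

Choose a $\QQ[[t]]$-point of $Z^\chi$ through $o$ whose image $b(t)$ is not contained in $\Delta$. By Hensel's lemma there is an $M$ such that, for every $k$, every $k[[t]]$-point congruent to $b(t)$ modulo $t^M$ lifts to $Z^\chi(k((t)))$. Let $b_M(t)$ be the truncation of $b(t)$ modulo $t^M$, and consider the polynomial curves
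\[
t\mapsto b_M(t)+t^Mv\qquad(v\in\AA^6).
\]
For general $v$ such a curve meets $\Delta$ transversally at smooth points, except at $t=0$.

Over $t\ne0$, the pull-backs of $Z^\chi$ to these curves have the irreducible total space $\GG_m\times Z^\chi$. So the generic one is irreducible over $\CC(v)$. Its function field embeds in $\CC(v)((t))$, and hence it is geometrically irreducible. A general rational $v$ therefore gives a regular $\Fb$-extension of $\QQ(t)$. It is unramified at $t=0$, where its specialization is $\chi$, and its inertia groups at the finite branch points are generated by $3$-transpositions. Now substitute $t^{|\Fb|}$ for $t$. This removes the ramification at $\infty$ and preserves the other properties; the extension stays regular because the substitution is totally ramified at $0$. This proves the first assertion.

By Beckmann's theorem (\cite{Beckmann}, Prop.\ 4.2) there is a finite set $\mathcal S$ of places of $\QQ$ with the following property. In every specialization at an unbranched point, the inertia group of a prime outside $\mathcal S$ is conjugate to a subgroup of the inertia group of a branch point. We may assume that $\mathcal S$ contains $2$ and $\infty$. If $t_0\in\QQ$ is close to $0$ at all places of $\mathcal S$, then by Krasner's lemma the specialization at $t_0$ is at these places conjugate to $\chi$. Hilbert's irreducibility theorem is compatible with such approximation conditions (\cite{Serre}, Ch.\ 3). So it provides infinitely many such $t_0$ that give linearly disjoint $\Fb$-extensions $L/\QQ$.

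For such an $L$, every nontrivial inertia group is generated by a $3$-transposition or by a conjugate of $\iota$, and so meets $\Fb'$ trivially. Hence $L$ is unramified over its quadratic subfield $L^{\Fb'}$. This subfield is imaginary, because complex conjugation is conjugate to $\iota\notin\Fb'$. Finally $\chi$ is unramified at $2$, and so $L/\QQ$ is tamely ramified.
\end{proof}

\end{document}
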